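\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\llangle}{\langle\negthinspace\langle}
\newcommand{\rrangle}{\rangle\negthinspace\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{An Adyan--Rabin theorem modulo the word problem}
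\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Groves, Manning and Wilton showed that geometric 3--manifold groups can be recognized from a finite presentation together with a solution to the word problem. We prove that finite groups cannot, even among residually finite groups. More generally, if a Markov property is preserved by direct products with finite groups and has witnesses with solvable word problem, then it is not recursive modulo the word problem.
\end{abstract}

\maketitle

\section{Introduction}

The basic obstruction to recognizing groups from their finite presentations is the theorem of Adyan and Rabin \cite{Adyan,Rabin}. A class $\cC$ of finitely presented groups is \emph{Markov} if it has two \emph{witnesses}: a group $G_+\in\cC$, and a finitely presented group $H$ that embeds in no member of $\cC$. The theorem says that membership of a Markov class can never be decided from a presentation. Its proof is a reduction from the word problem, so it is silent about presentations in which the word problem can be solved.

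From such presentations a good deal can be recognized. Groves and Wilton recognized free groups and limit groups \cite{GW}, and Touikan detected free splittings of groups without $2$--torsion \cite{Touikan}. Groves, Manning and Wilton \cite{GMW} introduced the notion of a class that is \emph{recursive modulo the word problem}, and proved that the closed geometric 3--manifold groups form such a class. Rauzy \cite{Rauzy} has discussed taking a finite presentation together with a word problem algorithm as the basic description of a group. In the other direction, Bridson and Wilton showed that the existence of a non-trivial finite quotient cannot be decided from these data \cite{BW}. That property is not Markov, however, and one is left to ask how much of the Adyan--Rabin theorem survives.

The first test is finiteness. A presentation of a finite group can always be confirmed to be one, so the problem is to confirm that a group is infinite. Lockhart showed that the word problem does not help for \emph{recursive} presentations \cite{Lockhart}. As far as we know, the question for finite presentations has remained open. We answer it.

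\begin{theorem}\label{thm:finite}
No algorithm decides, from a finite presentation and a solution to its word problem, whether the group presented is finite. This remains true if the group is known to be residually finite.
\end{theorem}

Our main result shows that the same failure is general. A precise and slightly stronger version is Theorem \ref{thm:main}.

\begin{theorem}\label{thm:intro}
Let $\cC$ be a Markov class whose witnesses have solvable word problem. If $\cC$ is closed under taking direct products with finite groups, then no algorithm decides membership of $\cC$ from a finite presentation and a solution to its word problem.
\end{theorem}

The closure condition holds for every class that is invariant under quasi-isometry, or under commensurability. Neither hypothesis can be dropped (Remark \ref{rem:sharp}). We list some special cases, without claiming that each one is new.

\begin{corollary}\label{cor:list}
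None of the following properties is recursive modulo the word problem: being periodic, amenable, hyperbolic, automatic, $\mathrm{CAT}(0)$, linear, residually finite, virtually free, virtually solvable, or virtually an aspherical closed 3--manifold group; having polynomial growth, polynomial Dehn function, finite asymptotic dimension, or the Haagerup property.
\end{corollary}

Our groups are Steinberg groups of finitely presented algebras, and the main difficulty is to solve the word problem in the kernel $K_2$. For this purpose we also construct a finitely presented algebra, with solvable word problem, whose tensor product with any algebra has trivial unstable $K_2$ (Theorem \ref{thm:Lambda}). This may be useful elsewhere.

Closest to our method are two recent preprints \cite{OAI1,OAI2}, in which a Steinberg group over a finitely presented graded algebra is shown to be infinite, periodic and residually finite. There too the kernel has to be detected in finite quotients. Our algebras are different, and we use no result of those papers. Several older ideas also appear below. The $2$--adic hierarchy of Section \ref{sec:labels} goes back to Robinson's tilings \cite{Robinson}, and the indexing of a computation by valuations to Aanderaa--Lewis \cite{AL} and Greenfeld--Tao \cite{GT}. Proposition \ref{prop:cut} is in the spirit of the cutting arguments of controlled $K$--theory \cite{GWY}. Lemma \ref{lem:split} adapts a construction of Neeman, Ranicki and Schofield \cite{NRS}.

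\section{Markov classes modulo the word problem}\label{sec:statement}

In this section we state the main theorem and reduce it to the construction of one group. The following definition is equivalent to the one in \cite{GMW}.

\begin{definition}
A class of groups $\cC$ is \emph{recursive modulo the word problem} if, for every set $\cD$ of finite presentations with uniformly solvable word problem, some algorithm halts on each $P\in\cD$ and decides whether $P$ presents a group in $\cC$.
\end{definition}

An algorithm that receives the solution to the word problem as a program, or as an oracle, gives such an algorithm for every $\cD$. Our negative results therefore apply to those formulations as well.

\begin{theorem}\label{thm:main}
Let $\cC$ be a class of finitely presented groups. Suppose that
\begin{enumerate}
\item there is a finitely presented group $G_+$ with solvable word problem such that $G_+\times F\in\cC$ for every finite group $F$; and
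\item there is a finitely generated group $H$ with solvable word problem that embeds in no member of $\cC$.
\end{enumerate}
Then $\cC$ is not recursive modulo the word problem.
\end{theorem}

For $i=0,1$, let $N_i$ be the set of $n\in\bN$ such that the $n$th Turing machine halts on input $n$ with output $i$. No recursive set contains $N_0$ and is disjoint from $N_1$.

\begin{theorem}\label{thm:sequence}
Let $H$ be a finitely generated group with solvable word problem. There are a finitely presented group $\Gamma$ and a computable sequence of words $u_n$ such that the groups $G_n=\Gamma/\llangle u_n\rrangle$ are direct factors of $\Gamma$, have uniformly solvable word problem, and satisfy the following.
\begin{enumerate}
\item\label{it:fin} $G_n$ is finite if and only if $n\in N_0$.
\item\label{it:H} If $n\in N_1$ then $H$ embeds in $G_n$.
\end{enumerate}
If \eqref{it:H} is omitted, then $\Gamma$ may be taken to be residually finite.
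\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:finite}, \ref{thm:intro} and \ref{thm:main}]
Let $\cD$ consist of the natural presentations of the groups $G_+\times G_n$. Its word problem is uniformly solvable. If $\cC$ were recursive modulo the word problem, then $\{n\mid G_+\times G_n\in\cC\}$ would be a recursive set containing $N_0$ and disjoint from $N_1$. This proves Theorem \ref{thm:main}, and with it Theorem \ref{thm:intro}. Theorem \ref{thm:finite} follows from the residually finite case of Theorem \ref{thm:sequence}, since $N_0$ is not recursive.
\end{proof}

\begin{example}
In Corollary \ref{cor:list}, take $G_+=\bZ^3$ and $H=\bZ^4$ for virtual 3--manifold groups, and $G_+=1$ otherwise. For $H$, take $\bZ$ (periodic), $\bZ^2$ (hyperbolic, virtually free), a free group of rank two (amenable, virtually solvable, polynomial growth), $BS(1,2)$ ($\mathrm{CAT}(0)$), $BS(2,3)$ (linear, residually finite), $\bZ\wr\bZ$ (asymptotic dimension), $SL_3(\bZ)$ (Haagerup), or a group whose word problem is solvable but not in NP (automatic, polynomial Dehn function).
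\end{example}

\begin{remark}\label{rem:sharp}
The free groups and the geometric 3--manifold groups show that closure under products with finite groups is needed. The groups with solvable word problem form a Markov class that is closed under such products and is trivially recursive modulo the word problem, so the hypothesis on $H$ is needed too. Our theorem does not apply to the classes of all nilpotent groups or all solvable groups, and we leave these cases open.
\end{remark}

\subsection{Outline}
Section \ref{sec:steinberg} collects facts about Steinberg groups and proves a cutting principle for them. In Section \ref{sec:labels} we define finitely presented algebras that describe five-dimensional boxes, labelled according to a $2$--adic hierarchy of levels. Section \ref{sec:Lambda} uses one such algebra to kill $K_2$. In Section \ref{sec:hide} we write a computation into the levels. One outcome forbids large boxes. The other makes a prescribed algebra appear as the coefficients of all sufficiently large boxes. The cutting principle shows that the finite boxes detect every element of the Steinberg group. The proof of Theorem \ref{thm:sequence} is completed in Section \ref{sec:proof}.

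\section{Steinberg groups}\label{sec:steinberg}

All algebras are associative and unital over $\bF_2$. Homomorphisms need not preserve the unit.

\subsection{First properties}
The Steinberg group $\St_m(R)$ has generators $x_{ij}(a)$, for $1\le i\neq j\le m$ and $a\in R$, and relations $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$ and
\[
[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\neq k),\qquad [x_{ij}(a),x_{kl}(b)]=1\quad (j\ne k,\ i\neq l).
\]
It maps onto the elementary matrix group $\EL_m(R)$, with kernel $K_2(m,R)$. The direct limit of these kernels is the abelian group $K_2(R)=H_2(\EL(R))$ \cite{Milnor}. We write $\St$ for $\St_5$, and use the same symbol for a homomorphism of algebras and the induced map of Steinberg groups. If $Y\ni1$ generates $R$, then the relations effectively rewrite each $x_{ij}(a)$ as a product of elements $x_{kl}(y)$ with $y\in Y$.

\begin{theorem}\label{thm:facts}
Let $R$ be an algebra.
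\begin{enumerate}
\item\label{it:KM} If $R$ is finitely presented then so is $\St(R)$.
\item\label{it:finite} If $R$ is finite then so is $\St(R)$.
\item\label{it:morita} The natural map $\St(M_t(R))\to\St_{5t}(R)$ is an isomorphism for all $t\geq1$.
\item\label{it:Ad} If $s^*s=1$ then $\Ad_s(a)=sas^*$ induces the identity on $K_2(R)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Item \eqref{it:KM} is a theorem of Krsti\'c and McCool \cite[Theorem 3]{KM}. For finite $R$ the kernel $K_2(5,R)$ is central (see the main theorem of \cite{Vor}). Since $\St(R)$ is perfect, \eqref{it:finite} follows from Schur's theorem. Voronetsky proved that merging two members of a complete family of at least four Morita equivalent orthogonal idempotents does not change the associated Steinberg group \cite[Proposition 1]{Vor}. Applying this repeatedly gives \eqref{it:morita}. Finally, on $\EL_m(R)\subseteq\EL_{2m}(R)$ the map in \eqref{it:Ad} is conjugation by the invertible matrix $\left(\begin{smallmatrix}s&1+ss^*\\0&s^*\end{smallmatrix}\right)$, and $GL(R)$ acts trivially on $K_2(R)$.
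\end{proof}

\begin{lemma}\label{lem:commute}
Let $e,f$ be orthogonal idempotents, $a\in eRe$ and $b\in fRf$. Then $x_{ij}(a)$ commutes with $x_{kl}(b)$.
\end{lemma}
\begin{proof}
This is immediate from the relations unless $(k,l)=(j,i)$. In that case write $x_{ij}(a)=[x_{in}(a),x_{nj}(e)]$ for a third index $n$, and apply the other cases.
\end{proof}

In particular, $\St(R_1\times R_2)=\St(R_1)\times\St(R_2)$.

\subsection{Cutting}
Let $R'$ be an algebra with orthogonal idempotents $e_\pi$ that sum to $1$, indexed by a finite metric space $\Pi$. Call $a\in R'$ \emph{short} if $e_\pi ae_{\pi'}=0$ whenever $d(\pi,\pi')>1$.

\begin{proposition}\label{prop:cut}
Let $w\in\St(R)$ be a product of $\ell$ elements $x_{jk}(y)$ with $y\in Y\subseteq R$. Let $U_1,\ldots,U_r\subseteq\Pi$, and let $\kappa_I\colon R\to R'$ be a homomorphism for each $I\subseteq\{1,\ldots,r\}$. Suppose that
\begin{enumerate}
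\item each $\kappa_I(y)$, for $y\in Y$, is short;
\item $\kappa_{I\cup\{i\}}(y)e_\pi=\kappa_I(y)e_\pi$ whenever $y\in Y$ and $\pi\in U_i$; and
\item every closed ball of radius $2^r\ell$ in $\Pi$ lies in some $U_i$.
\end{enumerate}
Then the product of the $2^r$ elements $\kappa_I(w)^{(-1)^{|I|}}$, in a suitable order, is trivial.
\end{proposition}
\begin{proof}
Let $P=\prod_IR'$, with the $e_\pi$ embedded diagonally, and let $\kappa=(\kappa_I)\colon R\to P$. The formula $\theta_i(a)_I=a_{I\cup\{i\}}$ defines commuting endomorphisms of $P$ that fix each $e_\pi$. Call $a\in P$ \emph{admissible} if it is short and $\theta_i(a)e_\pi=ae_\pi$ for all $i$ and all $\pi\in U_i$. Each $\kappa(y)$ is admissible. Admissibility is preserved by the $\theta_i$, and by right multiplication by sums of the $e_\pi$. Let $V_i$ be the set of points whose ball of radius $2^r\ell$ lies in $U_i$. Put
\[
w_0=\kappa(w),\qquad w_i=w_{i-1}\,\theta_i(w_{i-1})^{-1}.
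\]
We claim that $w_i$ is a product of $2^i\ell$ elements $x_{jk}(a)$, in which $a$ is admissible and $ae_\pi=0$ for all $\pi\in V_1\cup\dots\cup V_i$.

Suppose that $w_{i-1}=x(a_1)\cdots x(a_n)$ is such a product, with $n=2^{i-1}\ell$ and the indices suppressed. Let $f_t$ be the sum of the $e_\pi$ over the closed $t$--neighbourhood of $V_i$. By shortness,
\[
a_sf_{2s}\in f_{2s+1}Pf_{2s+1},\qquad a_t(1-f_{2t})\in(1-f_{2t-1})P(1-f_{2t-1}).
\]
For $s<t$ these corners are orthogonal. So Lemma \ref{lem:commute} gives $w_{i-1}=v'v''$, where
\[
v'=\prod_{t=1}^n x\big(a_t(1-f_{2t})\big),\qquad v''=\prod_{t=1}^n x(a_tf_{2t}).
\]
The $2n$--neighbourhood of $V_i$ lies in $U_i$, so $\theta_i(v'')=v''$. Hence $w_i=v'\theta_i(v')^{-1}$, which has the required form.

The $V_i$ cover $\Pi$, so $w_r=1$. The coordinate of $w_r$ indexed by $\varnothing$ is a product as in the statement.
\end{proof}

\section{Labelled algebras}\label{sec:labels}

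In this section we describe a hierarchy of levels by finitely many relations. The main point is that distant labels are forced to commute, although only nearby labels are assumed to.

\subsection{Definitions}
Let $D=\langle\sigma,\rho\mid\sigma^2,\rho^2\rangle$ and $\Delta=D^5$, with generators $\sigma_a,\rho_a$ for $1\le a\le5$. Our model is the action of $D$ on the $2$--adic integers $\bZ_2$ by $\sigma x=-1-x$ and $\rho x=-x$. Here $\sigma$ complements every binary digit of $x$, and $\rho$ complements the digits in positions above the valuation $v(x)$. Let
\[
\Omega=\big((\bZ_2\smallsetminus\bZ)\times\bF_2\big)^5,
\]
with coordinates $(x_a,o_a)$. The group $\Delta$ acts freely on $\Omega$, with both $\sigma_a$ and $\rho_a$ complementing $o_a$. Writing $[\,\cdot\,]$ for a truth value, consider the following functions on $\Omega$, for $a\neq b$:
\begin{gather*}
F_a=[v(x_a)=0],\quad L_{ab}=[v(x_a)\le v(x_b)],\quad S_{ab}=[v(x_a)=v(x_b)+1],\\
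W_{ab}=\text{the digit of $x_a$ in position $v(x_b)+1$},\quad O_a=o_a,\quad E_a=0.
\end{gather*}
They satisfy the relations below. In general $E_a$ will mark the ends of a box.

A \emph{label} is a symbol with one subscript, or two distinct subscripts, from $\{1,\ldots,5\}$. Each symbol occurs with all choices of subscripts. Certain labels, including $F_a,L_{ab},S_{ab},W_{ab},O_a,E_a$, are declared \emph{Boolean}. The subscript of $O_a$ and the first subscript of $W_{ab}$ are \emph{positional}. All other subscripts of all labels are \emph{level subscripts}. Put $Q_{ab}=L_{ab}L_{ba}$.

\begin{definition}
A \emph{labelled algebra} is generated by $\Delta$ and a finite set of labels containing those just listed. Its relations are those of $\Delta$, the following, and finitely many \emph{extra} polynomial relations among the labels.
\begin{itemize}
\item[(R1)] Boolean labels are idempotent and commute with all labels. A label commutes with $\sigma_c$ and $\rho_c$ if $c$ is not one of its subscripts.
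\item[(R2)] The labels $F_a,L_{ab},S_{ab}$ take only joint values of the form $[\ell_a=0]$, $[\ell_a\le\ell_b]$, $[\ell_a=\ell_b+1]$ with $(\ell_1,\ldots,\ell_5)\in\bN^5$. That is, the idempotents describing all other joint values are zero.
\item[(R3)] If $b$ is a level subscript of a label $f$, then $f$ commutes with $\rho_b$. If also $c$ is not a subscript of $f$, and $f'$ is obtained by changing $b$ to $c$, then $Q_{bc}f=Q_{bc}f'$.
\item[(R4)] Conjugation by $\sigma_a$ adds $1$ to each of $F_a$, $O_a$ and $W_{ab}$. Moreover,
\begin{gather*}
\rho_aO_a\rho_a=O_a+1+E_a,\qquad \rho_aW_{ab}\rho_a=W_{ab}+L_{ab}(1+E_a),\\
(1+L_{ab})(W_{ab}+S_{ab})=0.
\end{gather*}
\item[(R5)] $E_a\rho_a=E_a$.
\end{itemize}
\end{definition}

A labelled algebra $R$ is finitely presented. We view $\Delta$ as the vertex set of a product of five \emph{lines}, each with edges $\{\gamma,\sigma\gamma\}$ and $\{\gamma,\rho\gamma\}$. Edges of the second kind are called \emph{posts}. The \emph{reading} of a label $f$ at $\gamma\in\Delta$ is $f(\gamma)=\gamma^{-1}f\gamma$. By (R1) and (R3) it has one \emph{argument} for each subscript: a vertex of the corresponding line for a positional subscript, and a post of that line for a level subscript. We write $S(q,p)$, $W(\gamma_a,p)$ and so on. Let $\cA$ be the subalgebra generated by all readings, so that $R=\sum_\gamma\gamma\cA$.

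Conjugating the relations gives relations among readings. In particular, a Boolean reading commutes with every reading that can be taken at the same vertex. From (R5) we obtain the \emph{mirror identity}
\[
E(p)\,(y+y')\,E(p)=0,
\]
where $y$ is any reading and $y'$ is its reflection in the post $p$.

A \emph{configuration} assigns values in $\bF_2$ to the Boolean readings, in such a way that the mirror identities and all relations involving only Boolean readings hold. The configurations form a compact, totally disconnected $\Delta$--space $X$.

\subsection{Levels}

\begin{proposition}\label{prop:levels}
In a labelled algebra, every Boolean reading is central in $\cA$. Each configuration determines a \emph{threshold} $k\in\bN\cup\{\infty\}$, and assigns to certain posts an integer \emph{level} $j\le k$. The remaining posts are called \emph{high}, and the following hold.
\begin{enumerate}
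\item\label{it:alt} On each line, and for each integer $0\le j\le k$, the posts of level $j$ are every second post among those not of level less than $j$.
\item\label{it:compare} On posts that have levels, $F$, $L$ and $S$ compare those levels as in {\rm(R2)}. If $p$ has level $j$ and $q$ is high, then $F(q)=L(q,p)=0$, and $S(q,p)=0$ if $j<k$.
\item $E=0$ on posts of level less than $k$, and $E=1$ on posts of level $k$.
\item\label{it:local} Call a product of five segments a \emph{$j$--block} if each runs between two consecutive posts not of level less than $j$. For $j\le k$, the readings in any $j$--block determine the posts of level $j$, and whether $k=j$.
\end{enumerate}
\end{proposition}
\begin{proof}
The algebra $\cA$ embeds in the product of its subdirectly irreducible quotients. We work in one of these, where every central idempotent is $0$ or $1$, and show that all Boolean readings are scalars. The levels are constructed along the way, and the same construction applies to any configuration.

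Suppose that the levels less than $j$ have been assigned, with $E=0$ on them. Suppose also that they satisfy \eqref{it:alt} and \eqref{it:compare}, with the unassigned posts in the role of high posts and $j-1$ in the role of $k$. Every $2^j$th post is then unassigned. For an unassigned post $q$ on line $a$, put $\beta(q)=F(q)$ if $j=0$. If $j>0$, put $\beta(q)=S(q,p)$, where $p$ is a post of level $j-1$ on any other line. By (R3) the choice of $p$ does not matter.

We claim that $\beta$ alternates along the unassigned posts, and that it is central. For $j=0$, (R4) shows that all readings of $F_a$ agree up to adding $1$, and the claim follows from (R1). For $j>0$, follow $W(\gamma_a,p)$ as $\gamma_a$ moves along line $a$. By (R4) it changes by $1$ across each $\sigma$--edge and each assigned post, and it equals $\beta(q)$ at both vertices of an unassigned post $q$. There are $2^{j+1}-1$ changes between consecutive unassigned posts, so $\beta$ alternates. Furthermore, $\beta(q)$ differs from $W(\gamma_a,p)$ by a scalar, for \emph{every} $\gamma_a$. Given any reading $y$, choose $p$ on a line not used by $y$, and choose $\gamma_a$ to agree with the argument of $y$ on line $a$, if it has one. Then $y$ and $W(\gamma_a,p)$ can be read at a common vertex. So $\beta(q)$ commutes with $y$, which proves the claim.

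Thus $\beta(q)$ is a scalar. Give level $j$ to the posts with $\beta=1$. The new comparisons in \eqref{it:compare} follow from (R2), using $F$ if $j=0$, and a post of level $j-1$ on a third line otherwise. By (R3), $E$ has the same reading on all posts of level $j$. It can therefore be read on a line not used by a given reading, so it too is central, and is a scalar. If it is $1$, stop and set $k=j$. Otherwise continue, and set $k=\infty$ if the process never stops. Each step can be carried out inside one $j$--block, which gives \eqref{it:local}.

It remains to treat the other Boolean readings. If $k=\infty$ then each line has at most one high post. If $k<\infty$ then the high posts of a line are permuted transitively by reflections in posts of level $k$, and these reflections preserve all readings by the mirror identity. Fix a vertex $\gamma^0$ that lies on a high post in each line that has one. Call a reading \emph{reduced} if each argument is either given by $\gamma^0$, or is a post that has a level.

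Every reading without a positional argument equals a reduced one, by reflection. By (R4), moving a positional argument to $\gamma^0$ changes a reading by a polynomial in readings of $L$ and $E$. So $\cA$ is generated by reduced readings, and each Boolean reading is a polynomial in reduced Boolean readings.

Two reduced readings have at most four arguments between them. Those given by $\gamma^0$ are compatible. Each of the others is a post whose level occurs on every line, so by (R3) they can be moved to distinct unused lines. The two readings can then be taken at a common vertex. Hence the reduced Boolean readings are central, and so are scalars.
\end{proof}

There is therefore a homomorphism from the algebra of locally constant functions $X\to\bF_2$ to the centre of $\cA$. We write $1_Y$ for the image of the indicator of a clopen set $Y$. It is central in $R$ if $Y$ is $\Delta$--invariant. For $\xi\in X$, let $\cA_\xi$ be the quotient of $\cA$ in which the Boolean readings take the values given by $\xi$. By compactness, an element of $\cA$ that vanishes in every $\cA_\xi$ is zero.

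\subsection{Positions}
Let $X_h$ be the set of configurations of threshold greater than $h$. It is clopen and invariant, by Proposition \ref{prop:levels}\eqref{it:local}. The \emph{position} of $\xi\in X_h$ is the point $\pi$ of
\[
\Pi=\{0,\ldots,2^{h+1}-1\}^5
\]
such that $\pi_a$ is the distance, in line $a$, from the vertex $1$ to the nearest post not of level at most $h$. Give $\Pi$ the supremum metric, and let $e_\pi$ be the indicator of position $\pi$. In the algebra $1_{X_h}R$, the labels and the generators of $\Delta$ are short.

Call the post containing the vertex $1$ of line $a$ the \emph{base post} of that line. It has level $k\le h$ exactly when $\pi_a>0$ and $v(\lceil\pi_a/2\rceil)=k$.

\begin{lemma}\label{lem:cover}
For every $\ell$ there are $k_1<\dots<k_6=h$ with the following property. Let $U_i\subseteq\Pi$ be the set of positions at which no base post has level $k_i$. Then every ball of radius $2^6\ell$ lies in some $U_i$.
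\end{lemma}
\begin{proof}
Choose the $k_i$ with $2^{k_1}>2^7\ell+1$. On a ball of this radius, $\lceil\pi_a/2\rceil$ takes at most one value divisible by $2^{k_1}$. So each of the five lines rules out at most one of the six indices.
\end{proof}

\section{An algebra that kills $K_2$}\label{sec:Lambda}

Let $\bL$ be the Leavitt algebra \cite{Leavitt}, with generators $s_0,s_1,s_0^*,s_1^*$ and relations $s_i^*s_j=[i=j]$ and $s_0s_0^*+s_1s_1^*=1$. It is non-zero and has solvable word problem. Note that solvability of the word problem passes to tensor products, since linear dependence over $\bF_2$ can be tested by finitely many equations.

\begin{theorem}\label{thm:Lambda}
There is a finitely presented algebra $\Lambda$ with solvable word problem, containing $\bL$ as a unital subalgebra, such that $K_2(5,B_0\otimes\Lambda)=1$ for every algebra $B_0$.
\end{theorem}

Let $\Lambda$ be the labelled algebra with a non-Boolean label $y_a$ for each of the four generators $y$ of $\bL$. The extra relations are $E_a=0$, the relations of $\bL$ for each fixed subscript, and
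\[
(1+Q_{ab})(y_ay'_b+y'_by_a)=0
\]
for all generators $y,y'$ and all $a\neq b$. Every configuration has infinite threshold. In $\cA_\xi$, each post carries a copy of $\bL$. Two posts carry the same copy if they have the same level, or if both are high and $Q=1$ on them. In all other cases the two copies commute. (For two posts on one line, first use (R3) to move one that has a level to another line.)

\subsection{The word problem}
The algebra $\Lambda$ acts on $\bigoplus_{x\in\Omega}\bL^{\otimes\bN}$. The group $\Delta$ permutes the summands. On the summand indexed by $x$, the Boolean labels act by their values at $x$, and $y_a$ acts by left multiplication by $y$ in the tensor factor numbered $v(x_a)$. In particular $\Lambda\neq0$. Each $u\in\cA$ acts on that summand by an element $u(x)\in\bL^{\otimes\bN}$.

\begin{lemma}\label{lem:dense}
If $u\in\cA$ is non-zero, then $u(x)\neq0$ for some $x\in\Omega$ with rational coordinates.
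\end{lemma}
\begin{proof}
Choose $\xi$ such that $u\neq0$ in $\cA_\xi$. After translating, we may assume that the base post is high in each line that has a high post. Call these lines high.

To a vertex $\gamma$ of line $a$ attach $n_a(\gamma)\in\bZ_2$, whose digit in position $0$ is $F_a(\gamma)$, and whose digit in position $j+1$ is $W(\gamma,p)$ for any post $p$ of level $j$ on another line. By (R4) and Proposition \ref{prop:levels}, $v(n_a(\gamma))$ is the level of the post containing $\gamma$ (infinite if it is high), and $n_a(\gamma)=\gamma\,n_a(1)$.

Choose $x\in\Omega$ with $o_a=O_a(1)$, and with each $x_a$ rational and $2$--adically very close to $n_a(1)$, such that
\begin{enumerate}
\item[(i)] $L_{ab}$ and $S_{ab}$ have the same values at $x$ as in $\xi$, for all high lines $a,b$; and
\item[(ii)] $W_{ab}$ has the same value at $x$ as in $\xi$, for all high lines $b$ and all $a\neq b$.
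\end{enumerate}
For (i), take a tuple provided by (R2) and add a large constant to obtain the valuations. Condition (ii) then prescribes finitely many digits in very high positions. Two prescriptions for the same digit agree, by (R3). A prescription in a position at most $v(x_a)$ agrees with (i), by the last relation of (R4). So such an $x$ exists.

Fix a box in $\Delta$ containing $1$ and all the arguments in $u$. If the approximation is close enough, then the posts in the box that have levels keep them at $x$, while the high posts acquire much larger levels. The readings of $F$, $L$ and $S$ therefore agree on the box. The readings of $W$ and $O$ agree when the positional argument is $1$, and hence throughout the box by (R4).

Now substitute these Boolean values in $u$. This gives an element $\tilde u$ of a tensor power of $\bL$, with one factor for each copy described above that is carried by a post of the box. It is non-zero, since it maps to $u\in\cA_\xi$. Distinct factors correspond to distinct levels at $x$, so $u(x)\neq0$.
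\end{proof}

Since $\Delta$ acts freely on $\Omega$, a non-zero element $\sum\gamma u_\gamma$ of $\Lambda$ acts non-trivially on the unit of some summand with $x$ rational. That action is computable, so the non-zero words are recursively enumerable. The zero words are too, as $\Lambda$ is finitely presented. Hence $\Lambda$ has solvable word problem.

\subsection{Vanishing}
For $k\in\bN$ and a generator $y$ of $\bL$, put $y^{(k)}=\sum_p1_{Y_p}\,y(p)$. Here $p$ runs over $2^{k+1}$ consecutive posts of one line, and $Y_p$ is the set of configurations in which $p$ has level $k$. In every $\cA_\xi$ this element is the generator $y$ of the copy of $\bL$ at level $k$. Checking in each $\cA_\xi$, we see that the $y^{(k)}$ generate a unital copy $\bL^{(k)}$ of $\bL$, which is non-degenerate because $\bL$ is simple. It commutes with $\Delta$, with the Boolean readings, and with $\bL^{(k')}$ for $k'\neq k$. It also commutes with $y_ae_\pi$, unless the base post of line $a$ has level $k$ at position $\pi$.

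\begin{proof}[Proof of Theorem \ref{thm:Lambda}]
Let $B=B_0\otimes\Lambda$ and $w\in K_2(5,B)$. Let $Y$ consist of $B_0$ and the generators of $\Lambda$, and write $w$ as a product of $\ell$ elements $x_{jk}(y)$ with $y\in Y$. Choose $k_1,\ldots,k_6$ by Lemma \ref{lem:cover}, and put
\[
\delta_i=\Ad_{s_0^{(k_i)}}+\Ad_{s_1^{(k_i)}},\qquad \kappa_I=\prod_{i\in I}\delta_i.
\]
The $\delta_i$ are commuting endomorphisms of $B$, and $\delta_i$ fixes everything that commutes with $\bL^{(k_i)}$. In particular it fixes each $e_\pi$, and it fixes $ye_\pi$ for $y\in Y$ and $\pi\in U_i$. So Proposition \ref{prop:cut} applies, and in some order
\begin{equation}\label{eq:alt}
\prod_I\kappa_I(w)^{(-1)^{|I|}}=1.
\end{equation}
By Lemma \ref{lem:commute} and Theorem \ref{thm:facts}\eqref{it:Ad}, each $\delta_i$ acts on $K_2(B)$ as multiplication by $2$. So \eqref{eq:alt} says that the image of $w$ in $K_2(B)$ is killed by $(1-2)^6=1$. Hence $w$ dies in $\St_{5t}(B)$ for some $t\geq2$. By Theorem \ref{thm:facts}\eqref{it:morita}, it is then killed by the embedding $B\to M_t(B)$ in the upper left corner.

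In any $\bL^{(k)}$, the $t$ elements $s_0,\ s_1s_0,\ \ldots,\ s_1^{t-2}s_0,\ s_1^{t-1}$ define an isomorphism $M_t(B)\to B$, whose composition with the corner embedding is $\Ad_{s_0}$. So $\Ad_{s_0}(w)=1$, and $\Ad_{s_1}(w)=1$ by symmetry. Thus $\delta_i(w)=1$ for all $i$, and $\kappa_I(w)=1$ for all $I\neq\varnothing$. Now \eqref{eq:alt} gives $w=1$.
\end{proof}

\section{Hiding an algebra behind a computation}\label{sec:hide}

Fix a non-zero finitely presented algebra $A$. In this section we build a labelled algebra in which $A$ appears only after a Turing machine has halted with output $1$.

\subsection{Finite pieces}

\begin{lemma}\label{lem:split}
The algebra $M_{11}(A)$ has a finite presentation whose generators are partitioned into sets $Z_1,\ldots,Z_6$ with the following properties.
\begin{enumerate}
\item Each relator involves at most two of the sets.
\item For $J\subseteq\{1,\ldots,6\}$, let $A_J$ be presented by the generators in $\bigcup_{\nu\in J}Z_\nu$ and the relators that involve only these. If $|J|\le5$ then $A_J$ is finite.
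\end{enumerate}
\end{lemma}
\begin{proof}
By adding generators, present $A$ on a finite set $Y$ with relators of the form $\sum_iu_iv_i$, where $u_i,v_i\in Y\cup\{1\}$. Let $e_{ij}$, for $0\le i,j\le10$, be the matrix units. The set $Z_6$ consists of the $e_{jj}$, the elements $\iota_j=e_{j-1,j}$, and the elements $y'=ye_{0,5}$ and $y''=ye_{5,10}$ for $y\in Y$. Put $\bar\iota_j=e_{j,j-1}$, and let $Z_\nu=\{\bar\iota_\nu,\bar\iota_{\nu+5}\}$ for $\nu\le5$. Write $1'=\iota_1\cdots\iota_5$ and $1''=\iota_6\cdots\iota_{10}$.

We impose that the $e_{jj}$ are orthogonal idempotents with sum $1$, and that each generator lies in the appropriate $e_{ii}(\cdot)e_{jj}$. We also impose
\[
\iota_j\bar\iota_j=e_{j-1,j-1},\qquad\bar\iota_j\iota_j=e_{jj},\qquad y'1''=1'y'',\qquad\sum\nolimits_iu_i'v_i''=0,
\]
and the redundant relations $\bar\iota_i\bar\iota_j=0$ for $j\neq i-1$. The first two of the displayed relations provide a system of matrix units. The last two identify the corner with $A$. So this is a presentation of $M_{11}(A)$.

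If $6\notin J$ then every product of more than ten generators of $A_J$ vanishes. Suppose instead that $6\in J$ and $\nu\notin J$. View the generators as arrows between the vertices $0,\ldots,10$. Then $A_J$ is spanned by paths in which no $\iota_j$ is adjacent to $\bar\iota_j$. Consider the intervals $[0,\nu-1]$, $[\nu,\nu+4]$ and $[\nu+5,10]$. No arrow leads to an earlier interval, and each $y'$ or $y''$ leads to a later one. These paths therefore have bounded length.
\end{proof}

Every $A_J$ is non-zero, since it maps unitally to $M_{11}(A)$.

\subsection{The algebra $R$}
Fix a Turing machine with a one-way infinite tape, which on input $n$ simulates the $n$th machine on input $n$. Encode its run as usual by a tableau $t_n(i,j)$, giving the content of cell $i$ at time $j$. The contents lie in a finite alphabet $\Sigma$ and include the state of the head. Each cell at time $j+1$ is a fixed function of that cell and its neighbours at time $j$. The row at time $0$ consists of a symbol $\mathsf{start}$, then $n$ symbols $\mathsf{1}$, then blanks. We arrange that the run continues forever, and that $\Sigma$ has symbols $\mathsf{stop},\mathsf{c}_1,\ldots,\mathsf{c}_6$ such that:
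\begin{itemize}
\item $\mathsf{stop}$ occurs in cell $0$ if and only if $n\in N_0$;
\item all the $\mathsf{c}_\nu$ occur in cell $0$ if $n\in N_1$, and none does otherwise.
\end{itemize}

The labelled algebra $R$ has further Boolean labels $T_{ab}^\alpha$ for $\alpha\in\Sigma$ and $C_a^\nu$ for $1\le\nu\le6$. It has a non-Boolean label $z_a$ for each $z\in Z_1\cup\dots\cup Z_6$. Its extra relations are as follows, for all choices of distinct subscripts.

For fixed $a,b$ the $T_{ab}^\alpha$ are orthogonal with sum $1$. In the notation of (R2), we regard them as specifying the content of cell $\ell_a$ at time $\ell_b$, and impose these conditions.
\begin{itemize}
\item[(T1)] At time $0$, cell $0$ contains $\mathsf{start}$, every other cell contains $\mathsf{1}$ or a blank, and a blank is followed by a blank.
\item[(T2)] The transition rules hold.
\item[(T3)] Cell $0$ never contains $\mathsf{stop}$.
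\item[(T4)] $C_b^\nu=1$ if and only if cell $0$ contains $\mathsf{c}_\nu$ at time $\ell_b$.
\end{itemize}
Each instance mentions at most three cells and two times, so it can be written using $F$ and $S$ on five lines. For example, (T4) is $F_a(C_b^\nu+T_{ab}^{\mathsf{c}_\nu})=0$, and a transition $(\alpha,\beta,\gamma)\mapsto\delta$ gives
\[
S_{21}S_{32}S_{54}\,T^\alpha_{14}T^\beta_{24}T^\gamma_{34}\,(1+T^\delta_{25})=0.
\]
A post on which $C^\nu=1$ is said to have \emph{colour} $\nu$. By (T4), a post has at most one colour. The remaining relations are these.
\begin{itemize}
\item[(Z1)] If $z\in Z_\nu$ then $z_a=C_a^\nu z_a$ and $C_a^\nu C_b^\nu(z_a+z_b)=0$.
\item[(Z2)] Let $r$ be a relator from Lemma \ref{lem:split}. If it involves only $Z_\nu$, then $C_a^\nu r=0$, where its generators are given the subscript $a$. If it involves $Z_\nu$ and $Z_\mu$, then $C_a^\nu C_b^\mu r=0$, where these sets are given the subscripts $a$ and $b$.
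\end{itemize}
No extra relation mentions $E$.

\subsection{Finite orbits}
A configuration of finite threshold $k$ is invariant under reflection in every post of level $k$. It is therefore determined by its readings in a box whose size depends only on $k$. So there are finitely many configurations of threshold $k$. They are isolated in $X$, their orbits are finite, and they can be listed algorithmically. Below, a \emph{finite orbit} means an orbit of such configurations.

\begin{lemma}\label{lem:orbit}
Let $\cO$ be a finite orbit, and let $J$ be the set of colours that occur in it. Then $1_\cO R\cong M_{|\cO|}(A_J)$, and the images of the generators of $R$ are computable from $\cO$.
\end{lemma}
\begin{proof}
Let $\xi\in\cO$. Its stabilizer is generated by the reflections in posts with $E=1$. Indeed, modulo these, a symmetry preserves a segment between two consecutive such posts on each line. It cannot reverse the segment on line $a$, because $O_a$ changes across each of its edges.

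By (R5), each of these reflections $\tau$ satisfies $\tau1_\xi=1_\xi$. Hence $1_\xi R1_\xi=1_\xi\cA$ and $1_\cO R\cong M_{|\cO|}(1_\xi\cA)$. The algebra $1_\xi\cA$ is generated by the readings $z(p)$, where $z\in Z_\nu$ and $p$ has colour $\nu$. Two high posts on one line have the same readings. Any other two posts can be moved to distinct lines, using (R3). So (Z1) shows that $z(p)$ depends only on $z$, and (Z2) shows that $1_\xi\cA$ is a quotient of $A_J$.

Conversely, $R$ acts on $\bigoplus_{\eta\in\cO}A_J$. Here $\Delta$ permutes the summands, and the Boolean labels act by their values in $\eta$. For $z\in Z_\nu$, the label $z_a$ acts as $z$ if the base post of line $a$ has colour $\nu$ in $\eta$, and as $0$ otherwise. All the relations hold; for (R5), note that $\rho_a$ fixes $\eta$ when $E_a=1$ in $\eta$. Thus $1_\xi\cA=A_J$, and this action gives the isomorphism.
\end{proof}

\begin{theorem}\label{thm:residual}
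The map $\St(R)\to\prod_\cO\St(1_\cO R)$, where $\cO$ runs over the finite orbits, is injective.
\end{theorem}
\begin{proof}
Let $w$ lie in the kernel. Write it as a product of $\ell$ elements $x_{jk}(y)$, where $y$ is $1$ or a generator of $R$, and choose $k_1<\dots<k_6=h$ by Lemma \ref{lem:cover}. We have $R=R'\times R''$, where $R'=1_{X_h}R$ and $R''$ is a finite product of algebras $1_\cO R$. The image of $w$ in $\St(R'')$ is trivial, and we must prove the same for $\St(R')$.

For $I\subseteq\{1,\ldots,6\}$, let $\chi_a\in R'$ be the indicator of the condition that the base post of line $a$ has level $k_i$ for some $i\in I$. Define $\kappa_I\colon R\to R'$ by
\[
E_a\mapsto E_a+\chi_a,\qquad\rho_a\mapsto\chi_a+(1+\chi_a)\rho_a,
\]
sending every other generator to its image in $R'$. This declares the posts of those levels to be ends.

To see that $\kappa_I$ is well defined, note that $\chi_a$ commutes with all labels, with $\rho_a$, and with $\sigma_b$ and $\rho_b$ for $b\neq a$. So the relations of $\Delta$ and all the commutation relations are preserved. By Proposition \ref{prop:levels} we have $\chi_aE_a=0$ and $Q_{ab}\chi_a=Q_{ab}\chi_b$, which gives the rest of (R1) and (R3). For (R4) and (R5), multiply by $\chi_a$ and by $1+\chi_a$ in turn. In the first case $\rho_a$ and $E_a$ both become $1$, and the relations that mention them hold trivially. In the second case those relations are unchanged. No other relation mentions $E_a$ or $\rho_a$.

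Suppose that $I\neq\varnothing$, and let $k=\min_{i\in I}k_i$. Pulling back a configuration $\xi\in X_h$ by $\kappa_I$ does not change the readings in the $k$--block containing the vertex $1$, except that $E$ becomes $1$ on some of its bounding posts. These include the posts of level $k$. By Proposition \ref{prop:levels}\eqref{it:local}, the new configuration has threshold $k\le h$. Hence $\kappa_I(1_{X_h})=0$, so $\kappa_I$ factors through $R''$, and $\kappa_I(w)=1$.

The images of the generators under $\kappa_I$ are short. After right multiplication by $e_\pi$ with $\pi\in U_i$, they do not depend on whether $i\in I$. So Proposition \ref{prop:cut} gives $\kappa_\varnothing(w)=1$. Since $\kappa_\varnothing$ is the projection to $R'$, this completes the proof.
\end{proof}

\section{The groups $G_n$}\label{sec:proof}

We can now prove Theorem \ref{thm:sequence}. By Clapham's theorem \cite{Clapham}, a finitely generated group with solvable word problem embeds in a finitely presented one. So we may assume that $H$ is finitely presented. Put
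\[
A=\bF_2[H]\otimes\Lambda.
\]
This is a finitely presented algebra with solvable word problem.

\begin{lemma}\label{lem:embed}
For every $t\geq1$ we have $\St(M_t(A))=\EL_5(M_t(A))$, and this group contains a copy of $H$.
\end{lemma}
\begin{proof}
The equality is Theorem \ref{thm:Lambda}, with $B_0=M_t(\bF_2[H])$. By the Whitehead lemma, $\EL_5(M_t(A))$ contains a copy of $[A^\times,A^\times]$.

For a non-zero idempotent $e\in\bL\subseteq\Lambda$, the map $g\mapsto g_e=ge+1+e$ embeds $H$ in $A^\times$. Take $e=s_0s_0^*$, and write $e=e'+e''$ with $e'=s_0^2(s_0^*)^2$ and $e''=s_0s_1s_1^*s_0^*$. These three idempotents and their complements are all equivalent to $1$ in $\bL$, so $e,e',e''$ are conjugate in $\bL^\times$. Therefore $g_e,g_{e'},g_{e''}$ are conjugate in $A^\times$. As $g_e=g_{e'}g_{e''}$, it follows that $g_e\in[A^\times,A^\times]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sequence}]
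Let $R$ be the algebra of Section \ref{sec:hide} for this $A$, and let $\Gamma=\St(R)$. It is finitely presented by Theorem \ref{thm:facts}\eqref{it:KM}.

We first solve the word problem in $\Gamma$. Given a finite orbit $\cO$ and a word $w$, we can decide whether $w$ is trivial in $\St(1_\cO R)=\St(M_{|\cO|}(A_J))$. If $|J|\le5$, the Steinberg relations are an explicit finite presentation of a finite group. If $|J|=6$, then $A_J=M_{11}(A)$, and by Lemma \ref{lem:embed} we need only multiply matrices over $A$. By Theorem \ref{thm:residual}, listing the finite orbits therefore enumerates the non-trivial words. The trivial words can be enumerated from the presentation.

In a configuration of threshold $k$, every level at most $k$ occurs on every line. So the labels $T$ define a symbol $T(i,j)$ for all integers $0\le i,j\le k$, and these symbols obey (T1)--(T3). Let $Y_n\subseteq X_{n+1}$ be the set of configurations with $T(i,0)=t_n(i,0)$ for $0\le i\le n+1$. It is invariant and clopen. By Proposition \ref{prop:levels}\eqref{it:local}, the central idempotent $\varepsilon_n=1_{Y_n}$ can be computed from $n$ as a polynomial in the generators. Put $u_n=x_{12}(1+\varepsilon_n)$. We have
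\[
\Gamma=\St(\varepsilon_nR)\times\St((1+\varepsilon_n)R),
\]
and the Steinberg relations show that the second factor is the normal closure of $u_n$. So $G_n=\St(\varepsilon_nR)$. A product $\prod x_{ij}(a)$ is trivial in $G_n$ if and only if $\prod x_{ij}(\varepsilon_na)$ is trivial in $\Gamma$. The word problem in the groups $G_n$ is therefore uniformly solvable.

In a configuration in $Y_n$ of threshold $k$, conditions (T1) and (T2) give $T(i,j)=t_n(i,j)$ whenever $i+j\le k$. Thus cell $0$ records the true computation at all times up to $k$.

Suppose that $n\in N_0$. By (T3), the thresholds in $Y_n$ are less than the time at which $\mathsf{stop}$ appears. So $Y_n$ is a finite union of finite orbits. In each of them, no post that has a level is coloured, and the high posts of each line contribute at most one colour. Hence $|J|\le5$. By Lemmas \ref{lem:split} and \ref{lem:orbit} the algebra $\varepsilon_nR$ is finite, and so $G_n$ is finite by Theorem \ref{thm:facts}\eqref{it:finite}.

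Suppose that $n\notin N_0$. Any $x\in\Omega$ defines a configuration of infinite threshold, in which $T_{ab}$ records $t_n(v(x_a),v(x_b))$ and the colours are given by (T4). For $k>n+1$, keep a box bounded on each line by consecutive posts of level $k$, set $E=1$ on those posts, and extend by reflection. The check in the proof of Theorem \ref{thm:residual} shows that the result is a configuration. It lies in $Y_n$ and has threshold $k$. By Lemma \ref{lem:orbit}, $G_n$ has infinitely many non-trivial direct factors, so it is infinite. This proves \eqref{it:fin}.

If $n\in N_1$ and $k$ is large, then all six colours occur in the configuration just constructed. Its orbit $\cO$ gives a direct factor $\St(M_{11|\cO|}(A))$ of $G_n$, which contains $H$ by Lemma \ref{lem:embed}. This proves \eqref{it:H}.

Finally, omit the labels $z_a$ and the relations (Z1) and (Z2). The same arguments apply with every $A_J$ replaced by $\bF_2$, and they give everything except \eqref{it:H}. Each $\St(1_\cO R)$ is now finite, so $\Gamma$ is residually finite by Theorem \ref{thm:residual}.
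\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AL}
S.~O. Aanderaa and H.~R. Lewis, \emph{Linear sampling and the $\forall\exists\forall$ case of the decision problem}, J. Symbolic Logic \textbf{39} (1974), 519--548.

\bibitem{Adyan}
S.~I. Adyan, \emph{Algorithmic unsolvability of problems of recognition of certain properties of groups}, Dokl. Akad. Nauk SSSR \textbf{103} (1955), 533--535.

\bibitem{BW}
M.~R. Bridson and H.~Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. \textbf{202} (2015), 839--874.

\bibitem{Clapham}
C.~R.~J. Clapham, \emph{An embedding theorem for finitely generated groups}, Proc. London Math. Soc. (3) \textbf{17} (1967), 419--430.

\bibitem{GT}
R.~Greenfeld and T.~Tao, \emph{Undecidability of translational monotilings}, arXiv:2309.09504.

\bibitem{GMW}
D.~Groves, J.~F. Manning and H.~Wilton, \emph{Recognizing geometric 3--manifold groups using the word problem}, arXiv:1210.2101.

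\bibitem{GW}
D.~Groves and H.~Wilton, \emph{Enumerating limit groups}, Groups Geom. Dyn. \textbf{3} (2009), 389--399.

\bibitem{GWY}
E.~Guentner, R.~Willett and G.~Yu, \emph{Dynamical complexity and controlled operator $K$--theory}, arXiv:1609.02093.

\bibitem{KM}
S.~Krsti\'c and J.~McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

\bibitem{Leavitt}
W.~G. Leavitt, \emph{The module type of a ring}, Trans. Amer. Math. Soc. \textbf{103} (1962), 113--130.

\bibitem{Lockhart}
J.~Lockhart, \emph{Decision problems in classes of group presentations with uniformly solvable word problem}, Arch. Math. \textbf{37} (1981), 1--6.

\bibitem{Milnor}
J.~Milnor, \emph{Introduction to algebraic $K$--theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem{NRS}
A.~Neeman, A.~Ranicki and A.~Schofield, \emph{Representations of algebras as universal localizations}, Math. Proc. Cambridge Philos. Soc. \textbf{136} (2004), 105--117.

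\bibitem{OAI1}
OpenAI, \emph{An infinite finitely presented periodic group}, preprint, September 2026, github.com/openai/math.

\bibitem{OAI2}
OpenAI, \emph{An infinite finitely presented residually finite 2-group}, preprint, October 2026, github.com/openai/math.

\bibitem{Rabin}
M.~O. Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of Math. (2) \textbf{67} (1958), 172--194.

\bibitem{Rauzy}
E.~Rauzy, \emph{Remarks and problems about algorithmic descriptions of groups}, arXiv:2111.01190.

\bibitem{Robinson}
R.~M. Robinson, \emph{Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. \textbf{12} (1971), 177--209.

\bibitem{Touikan}
N.~Touikan, \emph{Detecting geometric splittings in finitely presented groups}, Trans. Amer. Math. Soc. \textbf{370} (2018), 5635--5704.

\bibitem{Vor}
E.~Voronetsky, \emph{Centrality of $K_2$-functor revisited}, J. Pure Appl. Algebra \textbf{225} (2021); arXiv:2004.08551.

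\end{thebibliography}

\end{document}
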